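\documentclass[journal]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\IEEEQED}{\IEEEQEDopen}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Polynomial fluctuations of track-before-detect statistics in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A target moving as a random walk on a $d$-dimensional grid is observed in noise. Its detection rests on the log-likelihood ratio, and the estimation of its trajectory on the Viterbi metric. When only noise is present, these are the free energy and the ground state energy of a directed polymer. Whether their fluctuations remain bounded for large $d$ is the long-standing question of the upper critical dimension of the Kardar--Parisi--Zhang class. It is proved that they do not. After $n$ frames the Viterbi metric fluctuates at least on the scale $n^{c/d}$, where $c>0$ is an absolute constant, and so does the log-likelihood ratio whenever its drift is non-zero. As a consequence, the sample size of the sequential probability ratio test (SPRT) has a polynomial spread. The proof is information-theoretic. It also shows that, for continuous edge weights with finite mean, the variance of first-passage percolation grows at least as a power of the distance, in every dimension and direction.
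\end{abstract}

\section{Introduction}
\IEEEPARstart{A}{ weak} moving target can be revealed only by integrating many frames along its unknown trajectory \cite{Bar1985}. If the motion is Markov, dynamic programming computes both the likelihood ratio and the metric of the maximum-a-posteriori (MAP) trajectory. Grossi and Lops \cite{Gro2008} combined an SPRT on the former with a MAP estimator and proved that, on a finite state space, the test is asymptotically optimal to first order. Their analysis depends on the drift of the log-likelihood ratio. Setting a threshold, or predicting how much the dwell time varies, also requires the size of the \emph{fluctuations} under noise alone. In practice these are approximated by Gaussian or extreme-value laws \cite{Ton1996, Joh2002}. For a fixed finite state space, products of random matrices give a rigorous theory \cite{Fuh2003}, but that theory does not cover a surveillance region wider than the reach of the target.

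On an unbounded grid, the likelihood ratio is the partition function of a directed polymer in a random environment \cite{Ari2008, Com2017, McC2026}. If the grid is replaced by a tree, which plays the role of $d=\infty$, the fluctuations of the best metric are bounded \cite{Der1988, Add2009}. It has been debated for decades whether the fluctuation exponent already vanishes at some finite $d$, called the upper critical dimension. Some theories place this dimension at or below four \cite{Las1997, Col2001}, while simulations \cite{Mar2002} and hierarchical models \cite{Coo1989} point the other way. The same question arises in first-passage percolation (FPP), where the divergence of the variance outside the plane is a well-known open problem \cite{Auf2017}.

The rigorous lower bounds known to the author concern planar models, i.e.\ one spatial coordinate and time, or FPP on $\mathbb{Z}^2$. There the variance is at least logarithmic \cite{Pem1994, New1995, Piz1997, Bat2020a}. A power law is available for exactly solvable weights \cite{Joh2000} and in directions where the limit shape is curved \cite{New1995}. In higher dimensions the inequality of \cite{Weh1990} gives no power law, and the general lower bound for the variance of FPP is a constant \cite{Kes1993}. The distance from the limit shape is known to diverge \cite{Nak2020}, but this does not bound the random fluctuations of a passage time.

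This paper settles the question. Its contributions are the following.
\begin{itemize}
\item[-] A general inequality is proved for statistics which grow when the data are increased along the estimated track. If the estimated state has entropy at most $D\ln n$, the statistic fluctuates at least on the scale $n^{c_0/D}$.
\item[-] In every dimension $d$, the MAP metric is shown to fluctuate at least on the scale $n^{c/d}$. The same is shown for the log-likelihood ratio whenever its drift is non-zero. Hence there is no finite upper critical dimension.
\item[-] Lower bounds are derived on the spread of the SPRT sample size and on the spacing of radar detection thresholds.
\item[-] The variance of FPP on $\mathbb{Z}^d$ is shown to grow polynomially, for every $d\geq2$ and in every direction.
\end{itemize}

Two ingredients of the general inequality have precedents. Modifying the weights along an optimal path is a standard device \cite{Ber1993, Bat2020a}, and a logarithmic entropy bound is used to control entropy increments in \cite{Ben2015}. The new step is to modify the path on a random Cantor set of epochs, built so that a sequential detector cannot find it.

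Section \ref{sec_model} describes the model and section \ref{sec_rule} the statistics. Section \ref{sec_asym} contains the main results, section \ref{sec_appl} the applications and section \ref{sec_concl} the conclusions. The two longer proofs are in the Appendix.

\paragraph*{Notation} Intervals $(a,b]$ of epochs are sets of integers, and $y_{i:j}=(y_i,\ldots,y_j)$. For an array $z=\{z_t(x)\}$, $z_t$ is frame $t$ and $z_{\leq t}$ collects the frames up to $t$. Marginals and conditionals of a distribution $\mu$ on trajectories are written $\mu(y_t)$, $\mu(y_{1:t}|y_t)$, and so on. $H$ is entropy and $I$ is mutual information, both in nats. The positive and negative parts of $\xi$ are $\xi^+$ and $\xi^-$.

\section{Problem formulation}\label{sec_model}
The resolution cells are the points of $\mathbb{Z}^d$, $d\geq1$. The target starts at $x_0=0$, and its trajectory has prior $p(x_{1:n})=\prod_{t=1}^n\nu(x_t-x_{t-1})$. The step distribution $\nu$ is symmetric and supported in $\{-v,\ldots,v\}^d$, where $v$ is the maximum speed.

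Each frame provides one measurement per cell. Under $H_0$ (noise only) all measurements are independent with density $f_0$. Under $H_1$ the one in the occupied cell has density $f_1$ instead. It is assumed throughout that $f_0$ and $f_1$ are mutually absolutely continuous, that $\ln(f_1/f_0)$ has a continuous distribution under $f_0$, and that
\[
A=1+\E_{f_0}[f_0/f_1]<+\infty .
\]

All probabilities below are computed under $H_0$. By the quantile transform, the log-likelihood ratio of cell $x$ in frame $t$ can be written as $\psi(Z_t(x))$. Here $\psi$ is strictly increasing and the $Z_t(x)$ are independent standard Gaussian variables, whose joint law is denoted by $P$.

\section{Detection and estimation procedure}\label{sec_rule}
The likelihood ratio and the MAP (or Viterbi) metric after $n$ frames are
\begin{align}
\Lambda_n&=\sum_{x_{1:n}}p(x_{1:n})\prod_{t=1}^n e^{\psi(Z_t(x_t))},\label{LR}\\
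V_n&=\max_{x_{1:n}}\Big\{\ln p(x_{1:n})+\sum_{t=1}^n\psi(Z_t(x_t))\Big\}.\label{MAP}
\end{align}
The procedure of \cite{Gro2008} stops at $\tau=\inf\{n:\Lambda_n\notin(\gamma_0,\gamma_1)\}$, where $0<\gamma_0<1<\gamma_1$. If the upper boundary is crossed, it declares a target and outputs the maximizer in (\ref{MAP}).

Let $m_n=\E\ln\Lambda_n$. By Jensen's inequality $m_n$ is superadditive and non-positive. Hence the drift $\lambda_0=\lim m_n/n$ exists, and $m_n\leq n\lambda_0\leq0$.

Two standard estimates will be needed. If $\kappa$ is a distribution on cells and $\xi=\ln\sum_x\kappa(x)e^{\psi(Z_t(x))}$, convexity gives $\E e^{|\xi|}\leq A$. In particular,
\begin{equation}
\E|\ln\Lambda_t-\ln\Lambda_{t-1}|\leq A.\label{incr}
\end{equation}
Next, let $W$ be the sum (\ref{LR}) restricted to a fixed set of trajectories of positive prior probability. Given the other frames, $\ln W$ depends on frame $t$ through a term of the form $\xi$. Its martingale differences $\zeta_t$ therefore satisfy $\E[e^{|\zeta_t|}|Z_{\leq t-1}]\leq A^2$. Since $e^{s\zeta}\leq1+s\zeta+s^2e^{|\zeta|}$ for $|s|\leq1$, one obtains $\E e^{s(\ln W-\E\ln W)}\leq e^{A^2s^2n}$, as in \cite{Liu2009}. Thus, for $N\leq e^n$ such sums, with arbitrary starting cells,
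\begin{equation}
\E\max_{i\leq N}\ln W_i\leq\max_{i\leq N}\E\ln W_i+2A\sqrt{n\ln N}.\label{maxineq}
\end{equation}

\section{Asymptotic analysis}\label{sec_asym}
The main inequality is stated in a setting that covers all the applications. Let $\mathcal{X}$ be countable, and let $Z=\{Z_t(x)\}_{t\in\mathbb{Z},x\in\mathcal{X}}$ be independent standard Gaussian variables with law $P$. A \emph{tracker} of horizon $n$ is a measurable family of distributions $\mu^z$ on $\mathcal{X}^n$. Its output $Y=Y_{1:n}$ is drawn from $\mu^Z$. Given a trajectory $y$ and a set of epochs $S\subset(0,n]$, let $z^S$ be the array obtained from $z$ by adding $1$ to $z_t(y_t)$ for each $t\in S$. Finally, let $F=F(Z)$ be a real statistic.

The following conditions are required for $P$-almost every $z$, every $y$ with $\mu^z(y)>0$, and all $t$ and $S$.

\begin{condition}\label{C1}
$\mu^z(y_{1:t}|y_t)$ depends on $z$ only through $z_{\leq t}$.
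\end{condition}
\begin{condition}\label{C2}
$\mu^{z^S}(y)\geq\mu^z(y)$. Moreover, there are functions $U_t(z,y)\geq1$, with $\sum_y\mu^z(y)\ln U_t(z,y)\leq1$, such that
\[
\mu^z(y_{1:t})\leq U_t(z,y)\,\mu^{z^S}(y_{1:t})\quad\text{whenever }S\subset(t,n].
\]
\end{condition}
\begin{condition}\label{C3}
There are functions $w_t(z,y)\geq0$ such that $F(z^S)\geq F(z)+\sum_{t\in S}w_t(z,y)$.
\end{condition}

\begin{remark}
Condition \ref{C1} is the principle of dynamic programming. Condition \ref{C2} says that reinforcing a track does not lead the tracker to abandon it. Condition \ref{C3} says that the statistic benefits from the reinforcement.
\end{remark}

\begin{theorem}\label{thm_main}
There are absolute constants $c_0,C_0>0$ and, for every $D\geq1$, an integer $n_0(D)$ with the following property. Assume conditions \ref{C1} -- \ref{C3}, with $n\geq n_0(D)$. Let $u\in\mathbb{R}$ be such that $P(F\geq u)\geq1/n$, and let $Q$ be the law of $(Z,Y)$ given $F\geq u$. If, for some $\epsilon>0$,
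\begin{equation}
\max_{t\leq n}H_Q(Y_t)\leq D\ln n,\qquad\frac1n\sum_{t=1}^nQ(w_t<\epsilon)\leq\frac1{10},\label{hyp}
\end{equation}
then
\[
P\big(F\geq u+\epsilon n^{c_0/D}\big)\geq e^{-C_0D}P(F\geq u).
\]
\end{theorem}

The proof, given in the Appendix, reinforces the track at polynomially many epochs while keeping the cost of the change of measure bounded. The set of epochs is built scale by scale. If the current pattern is detectable, it is placed at a random position in a longer window. That position can then be read from the data, which lowers the cost. Since the mean cost is non-negative, the pattern must be undetectable on most scales. Two undetectable patterns can be merged at a cost of order $D$, so the pattern can be doubled once every $O(D)$ scales.

Set $c=c_0/3$ and $C=2C_0+1$. A sequence of statistics $F_n$ is called \emph{spread} if, for every $\alpha\in(0,1)$ and all sufficiently large $n$,
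\begin{equation}
P\big(F_n\geq u+n^{c/d}\big)\geq e^{-Cd}P(F_n\geq u)\label{spread}
\end{equation}
for all $u$ with $P(F_n\geq u)\geq\alpha$. In that case, for large $n$, no interval shorter than $n^{c/d}$ contains $F_n$ with probability above $1-e^{-Cd}/2$. Taking $u$ to be a median also gives
\begin{equation}
\Var F_n\geq\tfrac14e^{-Cd}\,n^{2c/d}.\label{var}
\end{equation}

\begin{theorem}\label{thm_map}
For every $d\geq1$, the MAP metric $V_n$ is spread.
\end{theorem}
\begin{IEEEproof}
Let $\mu^z$ be the point mass at the maximizer in (\ref{MAP}), which is almost surely unique. Then $Y_{1:t}$ is the best trajectory ending at $Y_t$, which gives condition \ref{C1}. Reinforcing the maximizer leaves it the maximizer. So conditions \ref{C2} and \ref{C3} hold with $U_t=1$ and
\[
w_t=g_t:=\psi(Z_t(Y_t)+1)-\psi(Z_t(Y_t)).
\]
For large $n$, the entropy of $Y_t$ is at most $d\ln(2vn+1)\leq2d\ln n$.

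Fix $\eta>0$. The probability that some admissible trajectory has $|Z_t(x_t)|>z_0$ in at least $\eta n$ frames is at most $(2v+1)^{dn}2^nP(|Z_1(0)|>z_0)^{\eta n}$. This is below $2^{-n}$ if $z_0$ is large. Since $\psi$ is strictly increasing, $\epsilon=\inf_{|z|\leq z_0}\{\psi(z+1)-\psi(z)\}$ is positive. Hence, for large $n$ and for any tracker supported on admissible trajectories,
\begin{equation}
\frac1n\sum_{t=1}^nP(g_t<\epsilon)\leq2\eta.\label{gain}
\end{equation}
With $\eta=\alpha/20$, (\ref{hyp}) holds for $D=2d$, and theorem \ref{thm_main} gives (\ref{spread}).
\end{IEEEproof}

For the likelihood ratio, the tracker is the posterior distribution, whose weights are the terms of (\ref{LR}) divided by $\Lambda_n$. A reinforcement is now useful only if the cell has appreciable posterior probability. This is guaranteed by the next result. Its proof, in the Appendix, adapts to intermediate epochs the idea used for the endpoint in \cite{Bat2020b}.

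\begin{proposition}\label{prop_loc}
Let $\lambda_0<0$ and $\eta\in(0,1)$. There is $\epsilon>0$ such that, for every large $n$, the posterior tracker of some horizon $n'\in[n,n+\ln^2n]$ satisfies
\[
P\big(\mu^Z(Y_t)<\epsilon\big)\leq2\eta\quad\text{for all }t\leq n'.
\]
\end{proposition}

\begin{theorem}\label{thm_llr}
For every $d\geq1$, if $\lambda_0<0$ then $\ln\Lambda_n$ is spread.
\end{theorem}
\begin{IEEEproof}
Condition \ref{C1} follows from the product form of (\ref{LR}). By Jensen's inequality, condition \ref{C3} holds with $w_t=g_t\,\mu^Z(Y_t)$.

Passing from $z$ to $z^S$ multiplies the weight of a trajectory $x$ by $\prod_{s\in S}(1+(e^{g_s}-1)\ind\{x_s=y_s\})$. This factor is largest at $x=y$, so $\mu^{z^S}(y)\geq\mu^z(y)$. Expanding the product shows that $\mu^{z^S}$ is a mixture of the distributions obtained by conditioning $\mu^z$ to agree with $y$ on a subset of $S$. Let $S\subset(t,n]$. Since $\mu^z$ is Markov, $\mu^{z^S}(y_{1:t})$ is then an average of the numbers $\mu^z(y_{1:t}|y_{s:n})$ with $t<s\leq n+1$, where $s=n+1$ means no conditioning. One may therefore take
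\[
U_t=\max_s\frac{\mu^z(y_{1:t})}{\mu^z(y_{1:t}|y_{s:n})}=\max_s\frac{\mu^z(y_{s:n})}{\mu^z(y_{s:n}|y_{1:t})}.
\]
Under $\mu^z$, as $s$ decreases, the last ratio is a non-negative supermartingale started at $1$. Thus $\mu^z(U_t\geq r)\leq1/r$, and condition \ref{C2} holds.

Combine (\ref{gain}) and proposition \ref{prop_loc}, with $\eta=\alpha/80$. At the horizon $n'$, (\ref{hyp}) then holds with $D=2d$ and a fixed $\epsilon>0$, for every $u'$ with $P(\ln\Lambda_{n'}\geq u')\geq\alpha/2$. By (\ref{incr}),
\[
P\big(|\ln\Lambda_{n'}-\ln\Lambda_n|>\ln^3n\big)\leq A/\ln n.
\]
If $P(\ln\Lambda_n\geq u)\geq\alpha$, theorem \ref{thm_main} with $u'=u-\ln^3n$ gives
\begin{multline*}
P\big(\ln\Lambda_n\geq u+\epsilon n^{c_0/(2d)}-2\ln^3n\big)\\
\geq e^{-2C_0d}P(\ln\Lambda_n\geq u)-2A/\ln n.
\end{multline*}
This implies (\ref{spread}) for large $n$.
\end{IEEEproof}

The consequence for the sequential test is as follows.

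\begin{proposition}\label{prop_tau}
Let $\lambda_0<0$, $\delta=e^{-Cd}/8$ and $\gamma_1\geq1/\delta$. For all sufficiently small $\gamma_0$,
\[
\sup_{n\geq0}P\big(n<\tau\leq n+|\ln\gamma_0|^{c/(2d)}\big)\leq1-\delta.
\]
\end{proposition}
\begin{IEEEproof}
Suppose that the bound fails at $n$, and let $k=\lfloor|\ln\gamma_0|^{c/(2d)}\rfloor$. Since $\Lambda_t$ is a martingale of mean one, the upper boundary is crossed with probability at most $\delta$. By (\ref{incr}), the total variation of $\ln\Lambda_t$ over $[n,n+k]$ exceeds $Ak/\delta$ with probability at most $\delta$. Hence
\[
P\big(|\ln\Lambda_n-\ln\gamma_0|\leq Ak/\delta\big)\geq1-3\delta.
\]
As $\E|\ln\Lambda_n|\leq An$, for small $\gamma_0$ this forces $n\geq|\ln\gamma_0|/(4A)$, and so $2Ak/\delta<n^{c/d}$. Apply theorem \ref{thm_llr} with $\alpha=1/2$ and $u=\ln\gamma_0-Ak/\delta$. It shows that the complement of the displayed event has probability at least $4\delta$, a contradiction.
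\end{IEEEproof}

\section{Examples of application}\label{sec_appl}

\subsection{The radar case}
In the surveillance model of \cite{Gro2008}, a cell is indexed by azimuth, elevation, range and Doppler, so $d=4$. Take the steps to follow a discretized and truncated Gaussian law, and let the grid be wider than the reach of the target. For a Swerling-I target with signal-to-noise ratio $\rho$, the densities $f_0$ and $f_1$ are exponential with means $1$ and $1+\rho$. The assumptions of section \ref{sec_model} then hold with $A\leq2+\rho$.

Let $u_n(\alpha)$ be the largest threshold at which the dynamic programming detector $\{V_n\geq u\}$ has false alarm probability $\alpha$. For every $\rho$ and $\alpha$, and all large $n$, theorem \ref{thm_map} gives
\[
u_n\big(e^{-4C}\alpha\big)\geq u_n(\alpha)+n^{c/4}.
\]
In particular, an approximation of $V_n$ with a bounded or polylogarithmic scale parameter cannot remain valid as $n$ grows.

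Theorem \ref{thm_llr} and proposition \ref{prop_tau} apply, for instance, when $\rho-\ln(1+\rho)>H(\nu)$. Indeed, for $0<s\leq1$ one has $\E\Lambda_n^s\leq\varphi(s)^n$, where $\varphi(s)=\E_{f_0}[(f_1/f_0)^s]\sum_x\nu(x)^s$. Here $\varphi(1)=1$ and $\varphi'(1)=\rho-\ln(1+\rho)-H(\nu)>0$. So $\varphi(s)<1$ for some $s<1$, and $\lambda_0<0$.

For the simple random walk in Gaussian noise, $\psi(z)=\sqrt\rho\,z-\rho/2$, the hypothesis of theorem \ref{thm_llr} is also necessary. It is known that $\lambda_0<0$ for all $\rho>0$ if $d\leq2$. If $d\geq3$, there is $\rho_c\in(0,\infty)$ such that $\lambda_0<0$ exactly for $\rho>\rho_c$, and $\Lambda_n$ has an almost sure positive limit for $\rho\leq\rho_c$ (see \cite{Jun2025} and \cite[Theorems A and B]{Lac2025}). Thus $\ln\Lambda_n$ either converges or fluctuates polynomially.

Theorem \ref{thm_main} also covers finite state spaces. In Gaussian noise $g_t=\sqrt\rho$. Therefore, for \emph{any} Markov prior on at most $n^D$ cells and $n\geq n_0(D)$,
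\[
P\big(V_n\geq u+\sqrt\rho\,n^{c_0/D}\big)\geq e^{-C_0D}P(V_n\geq u)
\]
as long as $P(V_n\geq u)\geq1/n$.

\subsection{First-passage percolation}
Give the nearest-neighbour edges of $\mathbb{Z}^d$, $d\geq2$, independent non-negative weights with a common continuous distribution of finite mean. Let $T(0,x)$ be the least total weight of a path from $0$ to $x$.

\begin{theorem}\label{thm_fpp}
For any points $x^{(n)}$ with $\Vert x^{(n)}\Vert_\infty=n$, the sequence $-T(0,x^{(n)})$ is spread. In particular, for all $x$ far enough from the origin,
\[
\Var T(0,x)\geq\tfrac14e^{-Cd}\,\Vert x\Vert_\infty^{2c/d}.
\]
\end{theorem}
\begin{IEEEproof}
By symmetry, let the first coordinate of $x^{(n)}$ be $n$. Write the weights as $\phi(Z_e)$, with $\phi$ positive and strictly decreasing and $Z_e$ standard Gaussian.

Fix $\eta>0$. For large $z_0$, a union bound shows that, with probability at least $1-2^{-k}$, no self-avoiding path of $k$ edges from $0$ has more than $\eta k$ edges with $|Z_e|>z_0$. The largest exceptional $k$ therefore has mean at most $2$. With $\eta=1/2$, every longer path has weight at least $\phi(z_0)k/2$. Hence an optimal path exists, and its mean number of edges is at most $C'n$, where $C'$ depends only on $d$ and $\phi$. It is unique because the distribution is continuous. For general $\eta$, its mean number of edges with $|Z_e|>z_0$ is at most $2+\eta C'n$.

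Let frame $t$ consist of the edges whose endpoints have largest first coordinate $t$. Let $Y_t$ be the edge through which the optimal path first reaches first coordinate $t$. The part of the path ending with $Y_t$ is optimal among paths that use only frames up to $t$. So $Y_{1:t}$ is a function of $(Y_t,Z_{\leq t})$, which is condition \ref{C1}.

Lowering weights on the optimal path leaves it optimal. Conditions \ref{C2} and \ref{C3} thus hold for $F=-T(0,x^{(n)})$, with $U_t=1$ and $w_t=\phi(Z_{Y_t})-\phi(Z_{Y_t}+1)$.

Conditionally on an event of probability at least $\alpha$, the edge $Y_t$ is specified by $d-1$ integers, each of mean modulus at most $C'n/\alpha$. Its entropy is then at most $2d\ln n$ for large $n$. Taking $\eta=\alpha/(20C')$ gives the second part of (\ref{hyp}), and theorem \ref{thm_main} applies. The variance bound follows from (\ref{var}), since the sequence $x^{(n)}$ is arbitrary.
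\end{IEEEproof}

\section{Conclusions}\label{sec_concl}
Under noise alone, the MAP metric of a random walk target fluctuates at least as a power of the number of frames, whatever the dimension of the grid. The same is true of the log-likelihood ratio whenever its drift is non-zero, and of passage times in first-passage percolation. The proof uses the geometry mainly through the entropy of the estimated state. The constant $c$ obtained here is extremely small, so the bounds are qualitative and give no numerical design rule. The exact exponents and the limit laws remain open.

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\appendix

This Appendix contains the proofs of theorem \ref{thm_main} and proposition \ref{prop_loc}.

\begin{IEEEproof}[Proof of theorem \ref{thm_main}]
In this proof, expectations and informations refer to $Q$, extended to include the auxiliary random choices made below. Under $Q$ the conditional law of $Y$ given $Z$ is still $\mu^Z$. It will be used repeatedly that
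\begin{equation}
\E e^{-\xi}\leq1\quad\text{implies}\quad\E\xi\geq0\ \text{ and }\ \E\xi^-\leq1.\label{neg}
\end{equation}
Set $K=2^{10000}$, $R=K^2D$ and $h_j=(2K)^j$. Let $J$ be the largest integer with $4h_J\leq n$. For large $n$, $J\geq\ln n/(2\ln(2K))$.

\emph{Step 1: blocks and patterns.}
A \emph{block} of level $j$ is an interval $B=(a,b]\subset(0,n]$ with $b=a+2h$ and $h=h_j$. If $j\geq1$, its second half $(a+h,b]$ is the union of $K$ consecutive blocks $B_1,\ldots,B_K$ of level $j-1$, called its children. The children $B_{2i-1}$ and $B_{2i}$ are called \emph{twins}.

Let $\pi_B(y|z)$ be a version of the conditional distribution of $Y_{a+1:b}$ given $Y_{1:a}=y_{1:a}$ and $Z_{\leq b+h}=z_{\leq b+h}$.

To each block is attached a distribution $q_B(S|z,y)$ on the non-empty subsets of $(a+h,b]$, called \emph{patterns}. It depends only on $z_{\leq b+h}$ and $y_{1:b}$. Suppose that $q_B$ has been defined. Given $z'$, $y$ and $S$, let $z$ denote the array for which $z^S=z'$, and set
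\begin{align*}
G(y,S|z')&=\exp\sum_{t\in S}\big(z'_t(y_t)-\tfrac12\big),\\
\ell_B(y,S|z')&=G(y,S|z')\,\pi_B(y|z)\,q_B(S|z,y),\\
L_B(z',y)&=\sum_{y_{a+1:b}}\sum_S\ell_B(y,S|z').
\end{align*}
The function $L_B$ depends only on $z'_{\leq b+h}$ and $y_{1:a}$. For fixed $y$ and $S$, $G$ is the density of the shifted Gaussian law with respect to $P$. Changing variables term by term gives
\begin{equation}
\int L_B(z',y)\,P(dz'_{a+h+1:b+h})=1\label{norm}
\end{equation}
for all $z'_{\leq a+h}$ and $y_{1:a}$. A pattern $S$ of $B$ is called \emph{loud} if $L_B(z^S,y)\geq e^R$, and \emph{silent} otherwise.

The distributions $q_B$ are defined recursively. At level $0$ the pattern is $\{b\}$. At higher levels it is produced as follows.
\begin{enumerate}
\item Choose a child $B'$ uniformly, and let $B''$ be its twin.
\item Draw $S'$ from $q_{B'}$ and $S''$ from $q_{B''}$, independently.
\item Toss an independent coin with probability $1/R$ of heads.
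\item If it shows heads and both patterns are silent, return $S'\cup S''$; this is called a \emph{merge}. Otherwise return $S'$.
\end{enumerate}
This rule uses only $z_{\leq b+h}$ and $y_{1:b}$, as required. It satisfies
\begin{equation}
q_B(S')\leq\frac{q_{B'}(S')}K,\quad q_B(S'\cup S'')\leq\frac{2q_{B'}(S')q_{B''}(S'')}K.\label{qbound}
\end{equation}

Let $B^J$ be a block of level $J$ whose left end is uniform on $\{0,\ldots,\lfloor n/2\rfloor\}$, and draw its pattern with $(z,y)=(Z,Y)$. Following the chosen children gives blocks $B^J\supset\cdots\supset B^0$, with patterns $S^J\supset\cdots\supset S^0$. The blocks are independent of $(Z,Y)$. The left end of each $B^j$ takes any given value with probability at most $2/n$.

\emph{Step 2: decoders and costs.}
A \emph{decoder} for $B=(a,b]$ is a function $r(y,S|z')\geq0$, vanishing unless $S$ is a non-empty subset of $(a+h,b]$, such that
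\begin{equation}
\sum_{y_{a+1:n}}\sum_Sr(y,S|z')\leq\mu^{z'}(y_{1:a}).\label{dec}
\end{equation}
With $S$ drawn from $q_B$, its \emph{cost} is the random variable
\[
\Gamma=\ln\frac{G(Y,S|Z^S)\,\mu^Z(Y)\,q_B(S|Z,Y)}{r(Y,S|Z^S)}.
\]
By condition \ref{C3}, $F(Z)\geq u$ implies $F(Z^S)\geq u$. Changing variables for each $(y,S)$ and using (\ref{dec}), one finds for every $f\geq0$
\begin{align}
\E\big[e^{-\Gamma}f(Z^S)\big]&\leq\frac{\int_{F\geq u}f(z')\sum_{y,S}r(y,S|z')P(dz')}{P(F\geq u)}\notag\\
&\leq\E f(Z).\label{change}
\end{align}
In particular, (\ref{neg}) applies to every cost.

The \emph{direct decoder} of $B$ is
\[
r_B^\circ(y,S|z')=\mu^{z'}(y_{1:a})\,\frac{\ell_B(y,S|z')}{L_B(z',y)}\,\mu^z(y_{b+1:n}|y_{1:b}),
\]
where the ratio is read as zero if $L_B\in\{0,\infty\}$. Summing first over $y_{b+1:n}$ verifies (\ref{dec}). By condition \ref{C2}, its cost satisfies
\begin{equation}
\Gamma^\circ_B\leq\ln L_B(Z^S,Y)+\Delta_B+\ln U_a,\label{direct}
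\end{equation}
where $U_0=1$ and
\[
\Delta_B=\ln\frac{\mu^Z(Y_{a+1:b}|Y_{1:a})}{\pi_B(Y|Z)}.
\]
Note that $\E e^{-\Delta_B}\leq1$, so $\E\Delta_B^+\leq\E\Delta_B+1$.

Next consider twins $B_-=(a_1,a_2]$ and $B_+=(a_2,a_3]$, with patterns $S_-$ and $S_+$. Write $z'=z^{S_-\cup S_+}$ and $z''=z^{S_+}$. Their \emph{joint decoder} is
\[
\mu^{z'}(y_{1:a_1})\frac{\ell_{B_-}(y,S_-|z')}{L_{B_-}(z',y)}\frac{\ell_{B_+}(y,S_+|z'')}{L_{B_+}(z'',y)}\mu^z(y_{a_3+1:n}|y_{1:a_3}).
\]
The array $z''$ is determined by $z'$, $S_-$ and $y_{1:a_2}$. Summing the factors from right to left therefore verifies (\ref{dec}). The functions $\ell_{B_-}$ and $L_{B_-}$ do not involve the second half of $B_+$, so in them $z'$ can be replaced by $z^{S_-}$. The cost of this decoder, computed with $q_{B_-}q_{B_+}$ in place of $q_B$, is then at most
\begin{equation}
2R+\Delta_{B_-}+\Delta_{B_+}+\ln U_{a_1}\label{joint}
\end{equation}
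whenever both patterns are silent.

Finally, the \emph{recursive decoder} $r_B$ is defined. At level $0$ it is $\mu^{z'}(y)\ind\{S=\{b\}\}$. At higher levels, let $\sigma(z',y)$ be the first $i$ with $L_{B_i}(z',y)\geq e^R$, or $\infty$ if there is none. Let $\tilde r_i$ be the joint decoder of the $i$-th pair of twins, and set
\[
r_B=\frac1{3K}\sum_{i=1}^Kr_{B_i}+\frac13\sum_{i=1}^K\ind\{\sigma=i\}r_{B_i}+\frac2{3K}\sum_{i=1}^{K/2}\tilde r_i.
\]
The events $\{\sigma=i\}$ are disjoint, and each depends on $y$ only up to the left end of $B_i$. Each of the three terms thus contributes at most $\mu^{z'}(y_{1:a})/3$ to (\ref{dec}), and $r_B$ is a decoder. Let $\Gamma_j$ be the cost of $r_{B^j}$ at the pattern $S^j$.

\emph{Step 3: the information budget.}
For $0\leq t\leq n$ and $s\geq t$, let $\iota(t,s)=I(Y_{1:t};Z|Z_{\leq s})$. This is non-increasing in $s$, and it vanishes at $t=0$. Condition \ref{C1} gives
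\[
\iota(t,s)\leq\iota(t,t)=I(Y_t;Z|Z_{\leq t})\leq D\ln n.
\]
Let $\mathsf{d}(s)$ be the Kullback--Leibler divergence of the $Q$-law of $Z_{\leq s}$ from its $P$-law. It is non-decreasing and at most $-\ln P(F\geq u)\leq\ln n$.

Let $\mathcal{I}_B$ be the divergence of the law of $(Y_{1:a},Z_{\leq b+h})$ from the law obtained by redrawing $Z_{a+h+1:b+h}$ independently from $P$. By the chain rule,
\begin{align*}
\E\Delta_B&=\iota(a+2h,a+3h)-\iota(a,a+3h),\\
\mathcal{I}_B&=\iota(a,a+h)-\iota(a,a+3h)+\mathsf{d}(a+3h)-\mathsf{d}(a+h).
\end{align*}
Put $\Sigma(h)=\sum_{t=0}^n\iota(t,t+h)$, which is non-increasing and at most $nD\ln n$. Summing over the left ends $0\leq a\leq n-2h$ gives
\[
\sum_a(\E\Delta_B+\mathcal{I}_B)\leq2\big[\Sigma(h)-\Sigma(3h)\big]+2h(D+1)\ln n.
\]
Let $\theta_j$ be the average of $\E\Delta_B+\mathcal{I}_B+2$ over the random block $B=B^j$. Since $3h_j\leq h_{j+1}$, the differences of $\Sigma$ add up to at most $nD\ln n$. Also $\sum_{j<J}2h_j\leq n$. Multiplying by $2/n$ yields $\sum_{j<J}\theta_j\leq8D\ln n+2J\leq20DJ\ln(2K)$. Hence
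\begin{equation}
\frac{2K\ln K}R\sum_{j<J}\theta_j\leq J.\label{budget}
\end{equation}

Say that $B$ gives a \emph{false alarm} if $L_B(Z,Y)\geq e^R$ on the unmodified data. By (\ref{norm}) and the variational formula for the divergence, $\E\ln(1+L_B(Z,Y))\leq\mathcal{I}_B+\ln2$. Therefore
\begin{equation}
Q(\text{some child of }B^{j+1}\text{ gives a false alarm})\leq K\theta_j/R.\label{fa}
\end{equation}

\emph{Step 4: loud patterns are rare.}
Let $p_j$ be the probability that $S^j$ is loud. The passage from level $j$ to level $j+1$ changes the cost as follows.

If there is no merge, (\ref{qbound}) and the first term of $r_B$ give $\Gamma_{j+1}\leq\Gamma_j+\ln3$.

Suppose that $S^j$ is loud and that no child of $B^{j+1}$ gives a false alarm. Then there is no merge. The functions $L_{B_i}$ of the children preceding $B^j$ do not involve the second half of $B^j$, so they take the same values on $Z^{S^j}$ as on $Z$. Thus $\sigma(Z^{S^j},Y)$ is the index of $B^j$, and the second term of $r_B$ gives $\Gamma_{j+1}\leq\Gamma_j+\ln3-\ln K$.

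If there is a merge, (\ref{qbound}), (\ref{joint}) and the third term of $r_B$ give
\[
\Gamma_{j+1}-\Gamma_j-\ln3\leq2R+\Delta^+_{B_-}+\Delta^+_{B_+}+\ln U_{a_1}+\Gamma_j^-.
\]
The right-hand side is non-negative and independent of the coin, and its mean is at most $2R+2\theta_j$. A merge requires heads, which has probability $1/R$.

Combining the three cases with (\ref{fa}),
\[
\E\Gamma_{j+1}-\E\Gamma_j\leq\ln3+2+\frac{2\theta_j}R-\Big(p_j-\frac{K\theta_j}R\Big)\ln K.
\]

It remains to bound the initial cost. If $S^0=\{t\}$, condition \ref{C2} gives $\Gamma_0\leq Z_t(Y_t)+1/2$. The divergence of the law of $(Y_t,Z)$ from the product of the law of $Y_t$ with $P$ is at most $H_Q(Y_t)+\ln n$. Under that product, $Z_t(Y_t)$ is standard Gaussian. The variational formula then gives $\E Z_t(Y_t)\leq\sqrt{2(D+1)\ln n}$, so $\E\Gamma_0\leq J$ for large $n$.

Now sum over $j<J$, and use $\E\Gamma_J\geq0$ and (\ref{budget}):
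\begin{equation}
\sum_{j<J}p_j\leq\frac{6J}{\ln K}\leq\frac J{1000}.\label{rare}
\end{equation}

\emph{Step 5: a large pattern of bounded cost.}
By (\ref{budget}) and (\ref{rare}), there is a level $j\in[J/2,J)$ with $p_j+\theta_j/R\leq0.01$. Fix it, and let $\Gamma^\circ$ be the cost of the direct decoder of $B^j$ at $S^j$. By (\ref{direct}) and Markov's inequality,
\begin{equation}
Q(\Gamma^\circ>2R)\leq0.01.\label{cheap}
\end{equation}

Let $N$ be the number of merges in the passage from $S^0$ to $S^j$. For large $n$, at least $J/(3R)$ of the $j$ coins show heads, with probability at least $0.99$. A head fails to produce a merge only if one of two patterns is loud. By (\ref{rare}), the mean number of such heads is at most $2\sum_ip_i/R\leq J/(500R)$. It exceeds $J/(12R)$ with probability at most $0.03$. Hence
\begin{equation}
Q\big(N<J/(4R)\big)\leq0.04.\label{merges}
\end{equation}

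Write $S^0=\{t_0\}$. Conditionally on $Z$, $Y$ and $B^j=B$, for every pattern $S$ and every $t\in S$,
\[
\E\big[2^N\ind\{S^j=S,\,t_0=t\}\big]=q_B(S|Z,Y).
\]
This follows by induction on the level. The decision to merge depends only on the two patterns and the coin. In a merge, either twin is the chosen child with probability $1/2$, which cancels the extra factor $2$.

Let $w(S)=\sum_{t\in S}w_t$. The identity gives $\E[2^Nw_{t_0}/w(S^j)]\leq1$, with $0/0=0$. So $w(S^j)\geq2^Nw_{t_0}/100$ with probability at least $0.99$. Moreover, $t_0$ is independent of $(Z,Y)$ and takes each value with probability at most $2/n$. By (\ref{hyp}), $Q(w_{t_0}<\epsilon)\leq0.2$.

Together with (\ref{cheap}), (\ref{merges}) and condition \ref{C3}, this shows that, with probability at least $1/2$,
\[
\Gamma^\circ\leq2R\quad\text{and}\quad F\big(Z^{S^j}\big)\geq u':=u+\epsilon\,2^{J/(4R)}/100.
\]
Taking $f=\ind\{F\geq u'\}$ in (\ref{change}) gives $Q(F\geq u')\geq e^{-2R}/2$. Since $R=K^2D$ and $J\geq\ln n/(2\ln(2K))$, the theorem follows with $c_0=1/(12K^2\ln(2K))$ and $C_0=2K^2+1$.
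\end{IEEEproof}

\begin{IEEEproof}[Proof of proposition \ref{prop_loc}]
Let $W_k(x,x')$ be the sum (\ref{LR}) over $k$ frames, taken over trajectories from $x$ to $x'$. For even $k$, let $b_k=\E\ln W_k(0,0)$, so that $b_k\leq m_k\leq k\lambda_0$.

There are at most $(2vk+1)^d$ possible endpoints. By (\ref{maxineq}), some $x$ therefore has $\E\ln W_k(0,x)\geq m_k-o(k)$. By symmetry $W_k(x,0)$ has the same law as $W_k(0,x)$, so concatenation gives $b_{2k}\geq2m_k-o(k)$. Thus
\begin{equation}
b_k=k\lambda_0-o(k).\label{p2p}
\end{equation}
The mean $\beta_k=\E W_k(0,0)$ is the return probability of the walk. For even $k$, symmetry and the Cauchy--Schwarz inequality give $\beta_k\geq(vk+1)^{-d}$.

Fix an even $k$, and let $l$ be the largest multiple of $k$ not exceeding $\ln^2n$. The ratio $\Lambda_{n+l}/\Lambda_n$ is an average of at most $(2vn+1)^d$ variables distributed as $\Lambda_l$. By (\ref{maxineq}), $m_{n+l}-m_n\leq l\lambda_0+o(l)$. Hence, for large $n$, there is $n'\in[n,n+l]$ with
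\begin{equation}
m_{n'+k}-m_{n'}\leq k\lambda_0+1.\label{goodn}
\end{equation}

Fix $t\leq n'$, and let $\kappa$ be the posterior distribution of the cell occupied at epoch $t$, for the horizon $n'$. Insert $k$ fresh frames after frame $t$. Retain only the trajectories which, at the end of the inserted frames, are back in the cell they occupied at epoch $t$. This shows that
\begin{equation}
m_{n'+k}-m_{n'}\geq\E\ln\sum_x\kappa(x)W_k(x,x),\label{insert}
\end{equation}
with $W_k$ independent of $\kappa$. By Jensen's inequality, the conditional mean of the logarithm given $\kappa$ is always at least $b_k$.

Let $\mathcal{A}$ be the event that the cells with $\kappa(x)<\epsilon$ have total mass at least $\eta$. On $\mathcal{A}$, let $\kappa'$ be the normalized restriction of $\kappa$ to these cells. Then $\kappa\geq\eta\kappa'$ and $\max\kappa'\leq\epsilon/\eta$.

The variables $W_k(x,x)$ are identically distributed and integrable, and they have a finite range of dependence. By truncation and a variance bound, $\sum_x\kappa'(x)W_k(x,x)$ tends to $\beta_k$ in $L^1$ as $\max\kappa'\to0$. The reciprocal of this sum has mean at most $A^k/\beta_k$, so its logarithm is uniformly integrable. If $\epsilon=\epsilon(k,\eta)$ is small enough, the conditional mean in (\ref{insert}) is therefore at least $\ln(\eta\beta_k)-1$ on $\mathcal{A}$.

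From (\ref{goodn}) and (\ref{insert}) it follows that
\[
P(\mathcal{A})\,|b_k|\leq k\lambda_0-b_k+2-\ln(\eta\beta_k).
\]
The right-hand side is $o(k)$ by (\ref{p2p}), while $|b_k|\geq k|\lambda_0|$. So $P(\mathcal{A})\leq\eta$ if $k$ was chosen large enough, independently of $n$ and $t$. Finally, $P(\kappa(Y_t)<\epsilon)\leq P(\mathcal{A})+\eta\leq2\eta$.
\end{IEEEproof}

\end{document}
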